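\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=28mm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\A}{\mathbb A}\newcommand{\F}{\mathbb F}\newcommand{\G}{\mathbb G}
\newcommand{\Q}{\mathbb Q}\newcommand{\Z}{\mathbb Z}
\newcommand{\sF}{\mathcal F}\newcommand{\sH}{\mathcal H}\newcommand{\sL}{\mathcal L}
\newcommand{\sM}{\mathcal M}\newcommand{\sN}{\mathcal N}\newcommand{\sP}{\mathcal P}
\newcommand{\sQ}{\mathcal Q}\newcommand{\sR}{\mathcal R}\newcommand{\sT}{\mathcal T}
\newcommand{\sU}{\mathcal U}\newcommand{\sV}{\mathcal V}
\newcommand{\ZB}{\mathbf Z}\newcommand{\CB}{\mathbf C}
\DeclareMathOperator{\FT}{FT}\DeclareMathOperator{\Swan}{Swan}
\DeclareMathOperator{\End}{End}\DeclareMathOperator{\Ind}{Ind}
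\DeclareMathOperator{\Sym}{Sym}\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Aut}{Aut}\DeclareMathOperator{\Out}{Out}
\newcommand{\SL}{\mathrm{SL}}\newcommand{\GL}{\mathrm{GL}}\newcommand{\GU}{\mathrm{GU}}
\newcommand{\PSL}{\mathrm{PSL}}\newcommand{\PSU}{\mathrm{PSU}}\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sz}{\mathrm{Sz}}\newcommand{\Ru}{\mathrm{Ru}}

\begin{document}
\title{Airy sheaves, Suzuki groups, and the Rudvalis group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify the primitive Airy sheaves in characteristic $2$ that are not self-dual up to a twist, according to their geometric monodromy groups. The rank $D$ and the length of the Witt vector are arbitrary. Outside three explicit families the group contains $\SL_D$. The first family consists of Katz's sheaves $\sF_q$, with group $\Sz(q)$. The second is a one-parameter family of rank $28$ with group $\mu_4\circ2.\Ru$, where $\Ru$ is the Rudvalis group. The third consists of exterior squares. In particular, we determine which alternative holds for each sheaf in the $\Sz(q)/\SL_D$ dichotomy of Alp\"oge, Katz, Navarro, O'Brien, and Tiep.
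\end{abstract}

\maketitle
\tableofcontents

\section*{Introduction}
Starting from Gross's work \cite{Gr} on Deligne--Lusztig curves, Katz \cite{Ka-ERS} wrote down local systems on the affine line in characteristic $2$ and conjectured that their monodromy groups are the Suzuki groups. His construction uses Witt vectors. For a Witt vector $[a_1,\dots,a_j]$ of functions, write $\Psi[a_1,\dots,a_j]$ for the Artin--Schreier--Witt sheaf attached to the character $z\mapsto\exp(2\pi iz/2^j)$ of $W_j(\F_2)=\Z/2^j\Z$. Thus $\Psi[b]=\Psi[0,b]$ is the usual $\sL_{\psi(b)}$, and
$$\Psi[a,b]\otimes\Psi[a',b']\cong\Psi[a+a',\,b+b'+aa'],\qquad \Psi[a^2,b^2]\cong\Psi[a,b].$$
An {\it Airy sheaf} \cite{Such} of rank $D$ is the Fourier transform $\sF=\FT(\sL)$ of a lisse rank one sheaf $\sL$ on $\A^1$ with $\Swan_\infty(\sL)=D+1$. We use $x$ as the coordinate for $\sL$ and $T$ as the coordinate for $\sF$, and we assume $D\ge2$. For $n\ge1$ put $q_0:=2^n$, $q:=2q_0^2$, and $t:=q-2q_0+1$. Katz's sheaf, of rank $q_0(q-1)$, is
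$$\sF_q:=\FT(\sL_q),\qquad \sL_q:=\Psi[x^t,f_q(x)],\qquad f_q(x):=\sum_{i=1}^nx^{(1+2^i)t}.$$

Alp\"oge, Katz, Navarro, O'Brien, and Tiep \cite{AKNOT} studied the sheaves $\sF(q,f):=\FT(\Psi[x^t,f(x)])$ with $\deg f=(q_0+1)t$. When $f$ is a polynomial in $x^t$, they proved that the geometric monodromy group is $\Sz(q)$ or $\SL_D$ \cite[Theorem 8.4]{AKNOT}. They settled the case of $\sF_8$ by a computer calculation, and they gave examples with group $\SL_D$.

Here we remove the restrictions on the shape of the Witt vector, on its length, and on the rank, and we decide in every case which group occurs. Call $\sF$ {\it quasi-self-dual} if $\sF^\vee\cong\sF\otimes\Psi[hT]$ for some constant $h$, or equivalently if $\sL^{-1}\cong\sL(x+h)$. We keep only two properties of the sheaves $\sF(q,f)$: they are primitive, and they are not quasi-self-dual. Call $\FT(\sL')$ {\it equivalent} to $\FT(\sL)$ if $\sL'\cong\sL(ax+b)^{\pm1}\otimes\Psi[cx]$ with $a\neq0$.

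Our main result, Theorem \ref{main}, says that the monodromy group of a primitive Airy sheaf which is not quasi-self-dual contains $\SL_D$, unless the sheaf is equivalent to a member of one of three families. The first family consists of the $\sF_q$, whose group is indeed $\Sz(q)$. The second is
$$\sR_{\theta,\lambda}:=\FT\Bigl(\Psi\bigl[\lambda y^5,\ \lambda^3y^{15}+\theta^{-1}\lambda y^7\bigr]\otimes\Psi\bigl[\theta x,\ \theta^{-1}x^3\bigr]\Bigr),\qquad y:=x^2+x,$$
where $\theta^3+\theta+1=0$ and $\lambda\ne0$. These sheaves have rank $28$, and for every $\lambda\neq0$ their group is the central product $\mu_4\circ2.\Ru$. The third family consists of exterior squares of certain Airy sheaves built from Witt vectors of length $3$. As a consequence, for $q\ge32$ and an arbitrary $f$, the sheaf $\sF(q,f)$ has finite monodromy exactly when it is a translate of $\sF_q$ or of its dual (Corollary \ref{cor-source}). Quasi-self-dual sheaves, which include all those with $\sL$ of order $2$, are not treated here.

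Several sporadic groups have been realized by rigid local systems by Katz, Rojas-Le\'on, and Tiep; see for instance \cite{KRLT}. We know of no earlier such realization of the Rudvalis group.

The slope argument of \S1 goes back to \v{S}uch \cite{Such}, who also studied Airy sheaves with infinite monodromy. Sections 1 and 3 overlap in part with \cite[\S11]{Such} and \cite[\S5]{AKNOT}. The ramification formula of \S2 is a class two, characteristic $2$ instance of the kind of formula found by Abrashkin \cite{Ab}. The classification of finite simple groups enters in \S4. The use of the Suzuki curve in \S5 is due to Gross and Katz. In \S6 we obtain Rudvalis coverings by gluing an $\Sz(8)$-covering to a covering with solvable group, by the patching method of Raynaud \cite{Ray} and Harbater \cite{Ha}. We use published tables of characters and subgroups, but no machine computation.

\section{Background results on slopes and normal subgroups}
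We work over $k:=\overline{\F_2}$, with $\overline{\Q_\ell}$-coefficients, $\ell\ne2$. Let $\sF=\FT(\sL)$ be an Airy sheaf of rank $D=2^am$ with $m$ odd. Let $G\le\GL(V)$ be its geometric monodromy group, and let $I$ be the inertia group at $\infty$. Cohomology is that of $\A^1$. We recall three standard facts.

First, the local Fourier transform is an involution on the representations of $I$ with all slopes $>1$, and it computes the part of slope $>1$ of a Fourier transform at $\infty$. A lisse sheaf of rank $D$ on $\A^1$ is Airy if and only if all its slopes are $1+1/D$, and it is then determined by its restriction to $I$. See \cite[\S\S2.3--2.4]{La} and \cite[\S\S7.4--7.5]{Ka-ESDE}. These statements hold over any algebraically closed field of characteristic $2$.

Second, for Airy sheaves $\sF_i=\FT(\sL_i)$ and $h\in k$, the Plancherel formula gives
\begin{equation}\label{planch}
h^1_c(\sF_1\otimes\sF_2\otimes\Psi[hT])=h^1_c(\sL_1(x+h)\otimes\sL_2).
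\end{equation}
Since $\sF^\vee=\FT(\sL^{-1})$ and $\sF$ is irreducible, it follows that
\begin{equation}\label{rigid}
H^*_c(W)=0\ \text{ and }\ \Swan(W)=\dim W\quad\text{for every summand $W$ of }\End^0(V).
\end{equation}

Third, $\sF$ is primitive if and only if $\End^0(V)$ has no summand of dimension one, if and only if $\sL(x+h)\not\cong\sL$ for all $h\ne0$ \cite[Theorems 5.2, 5.4]{AKNOT}.

For a representation $W$ of $I$, let $r(W)$ be the sum of $\max(\sigma-1,0)$ over its slopes $\sigma$, counted with multiplicity. This is an integer by the Hasse--Arf theorem. If $I$ acts through its image in $G$, then $r(W)\le\dim(W)/D$.

\begin{lem}\label{small}
Let $W$ be an algebraic representation of $G$ or, if $G$ is finite, a representation over $\overline{\F_p}$ with $p$ odd.
\begin{enumerate}[\rm(i)]
\item If $W$ is irreducible and $r(W)=0$, then $W\cong\Psi[hT]$ for some $h$. This applies to every irreducible $W$ with $\dim W<D$.
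\item If $W$ is orthogonal, then $r(W)$ is even.
\item If $G$ is finite, then the character of $V$ has values in $\Q(\mu_{2^\infty})$.
\end{enumerate}
\end{lem}

\begin{proof}
(i) The characters of $I^1/I^{1+}$ are the $\Psi[hT]$. So some $W\otimes\Psi[hT]$ has all slopes $\le1$ and some slope $<1$. Its Euler characteristic is positive, so its $H^2_c$ is nonzero.

(ii) For general $h$, the sheaf $W\otimes\Psi[hT]$ is orthogonal and totally wild. Its $H^1_c=H^1$ has dimension $r(W)$ and carries a nondegenerate alternating form.

(iii) The arithmetic monodromy group normalizes the finite irreducible group $G$. After extending the base field and making a constant twist, it equals $G$. By Chebotarev's theorem, any $g\in G$ and the identity are then Frobenius elements over a common finite field. So $\Tr(g)/D$ is a quotient of two sums of $2$-power roots of unity.
\end{proof}

In particular every linear character of $G$ has order at most $2$, so $\ZB(G)$ is finite. By \cite[1.14]{Ka-GKM}, the image $J$ of $I$ in $G$ is irreducible. It is therefore finite, and $J=Q\rtimes C$, where $Q$ is the image of wild inertia and $C$ is cyclic of odd order. Moreover $V|_Q$ is a sum of $m$ distinct irreducibles of dimension $2^a$, which $C$ permutes transitively.

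Let $Z_0$ be the last nontrivial ramification subgroup of $J$. It is elementary abelian and central in $Q$, and $V^{Z_0}=0$. It embeds in a line over $k$ on which $C$ acts by a character of order $m$, the odd part of the denominator of the break $1+1/D$; cf.\ \cite[Chapter IV]{Se}. Consequently:
\begin{equation}\label{Z0}
\begin{array}{c}Z_0\cong\F_2(\mu_m)\text{ is an irreducible $C$-module, and}\\
V|_{Z_0}\text{ consists of $m$ nontrivial characters, each of multiplicity $2^a$.}\end{array}
\end{equation}
If $m>1$, then $Z_0=[Z_0,C]$ and $Z_0\cap\ZB(G)=1$.

\begin{prop}\label{structure}
Suppose that $\sF$ is primitive. Then $G$ has a normal subgroup $L$, irreducible on $V$, such that either $L=G^\circ$ is a simple algebraic group of dimension $\ge2D$, or $G$ is finite and $L$ is quasisimple. If $\sF$ is not quasi-self-dual, then $V|_L$ is not self-dual.
\end{prop}

\begin{proof}
(i) By Lemma \ref{small}, every nonzero orthogonal summand of $\End^0(V)$ has $r\ge2$, and so has dimension $\ge2D$. Let $M$ be a noncentral closed normal subgroup of $G$. By primitivity $V|_M$ is isotypic, so $V=V_1\otimes V_2$ with $M$ irreducible on $V_1$ and scalar on $V_2$. Both $\End^0(V_i)$ are orthogonal summands of $\End^0(V)$, and one has dimension $<D$. Hence $\dim V_2=1$, and $M$ is irreducible.

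Take $M=G^\circ$ if $G$ is infinite. Otherwise let $M/\ZB(G)$ be a minimal normal subgroup of $G/\ZB(G)$. Unless $M$ is abelian modulo scalars, $L:=[M,M]$ is a central product of $j$ quasisimple factors, which $G$ permutes transitively. Then $D=d^j$, and $\End^0(V)$ has an orthogonal summand of dimension $j(d^2-1)$. The inequality $j(d^2-1)\ge2d^j$ forces $j=1$. In the infinite case, $\mathrm{Lie}(L)$ is an orthogonal summand of $\End^0(V)$, so $\dim L\ge2D$.

(ii) Suppose that $G$ is finite and that $\bar M:=M/\ZB(G)$ is an elementary abelian $p$-group. Its commutators give scalars of order $p$, so $p=2$ by Lemma \ref{small}(iii). Now $\End(V)$ is a direct sum of lines indexed by $\bar M$. Let $\Omega$ be the $G$-orbit of a nontrivial element of $\bar M$ fixed by $Q$. It defines a connected finite \'etale covering $Y\to\A^1$. The corresponding summand of $\End^0(V)$ is the direct image of a rank one sheaf $\sN$ of order $\le2$ on $Y$.

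By \eqref{rigid}, $H^*_c(Y,\sN)=0$. So $\sN$ is nontrivial and $2-2g(Y)=\sum_y(1+\Swan_y\sN)$, summed over the points $y$ at infinity. Thus $g(Y)=0$, the sheaf $\sN$ is wild somewhere, and there is only one $y$. Hence $J$ is transitive on $\Omega$, and its normal subgroup $Q$ acts trivially. The covering is then tame, hence trivial. So $\End^0(V)$ has a summand of dimension one, a contradiction.

(iii) If $V|_L$ is self-dual, then $V^\vee$ is the twist of $V$ by a linear character of $G$, that is, by some $\Psi[hT]$.
\end{proof}

\section{Ramification in class two, and stationary phase}
In this section $k$ may be any algebraically closed field of characteristic $2$.

\subsection*{2A. Torsors under groups of class two}
Let $\Gamma$ be a central extension of $A$ by $N$, where $A$ and $N$ are finite $\F_2$-vector spaces. It is determined by its squaring map $A\to N$. Choose a bilinear $B:A\times A\to N$ such that $B(a,a)$ is this map. Then $\Gamma=A\times N$ with
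$$(a,z)(a',z')=(a+a',\,z+z'+B(a,a')).$$
Write $\langle a,a'\rangle:=B(a,a')+B(a',a)$ for the commutator.

For a $k$-algebra $R$, extend $B$ bilinearly, and let $F$ act on $A\otimes R$ and $N\otimes R$ by squaring on $R$. For $\alpha\in A\otimes R$ and $\beta\in N\otimes R$, the equations
$$FX+X=\alpha,\qquad FY+Y=B(X,\alpha)+\beta$$
define a $\Gamma$-torsor $\sT(\alpha,\beta)$, with $\Gamma$ acting by left multiplication on $(X,Y)$. For $\Xi\in A\otimes R$, right multiplication by $(\Xi,0)$ gives
\begin{equation}\label{gauge}
\sT(\alpha,\beta)\cong\sT\bigl(\alpha',\ \beta+B(\Xi,\alpha')+B(\alpha,F\Xi)\bigr),\qquad\alpha':=\alpha+F\Xi+\Xi .
\end{equation}
By Artin--Schreier theory, every $\Gamma$-torsor over $k((1/s))$ is some $\sT(\alpha,\beta)$ in which $\alpha$ and $\beta$ are {\it odd} polynomials in $s$, meaning that only odd exponents occur.

Suppose that $\mu_m$, with $m$ odd, acts on $\Gamma$ and that $B$ is equivariant. Put $s^m=T$. A vector of $A\otimes k$ or $N\otimes k$ has {\it weight} $j\in\Z/m\Z$ if each $\zeta\in\mu_m$ acts on it by $\zeta^j$. A series in $s$ with exponents in $\Z[1/2]$ is {\it equivariant} if its coefficient of $s^j$ has weight $j$ for all $j$. For equivariant $\alpha,\beta$, the torsor $\sT(\alpha,\beta)$ is a $\Gamma\rtimes\mu_m$-torsor over the punctured $T$-line. Since $m$ is odd, every homomorphism $I\to\Gamma\rtimes\mu_m$ lifting the Kummer character arises in this way from equivariant odd polynomials. We freely adjoin square roots of coordinates, since this does not affect \'etale coverings.

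\begin{lem}\label{theta}
Let $\alpha,\beta$ be odd polynomials in $s$, and put
$$\Theta:=B(\alpha,\alpha)+\sum_{e\ge1}\langle\alpha,F^{-e}\alpha\rangle+\beta .$$
For real $v>\max(0,\deg\alpha)$, all upper breaks of $\sT(\alpha,\beta)$ over $k((1/s))$ are $\le v$ if and only if $\deg\Theta\le v$.
\end{lem}

\begin{proof}
We use the following description of the upper numbering \cite{AS}. For rational $w>0$, all breaks are $<w$ if and only if the pullback by $s\mapsto s(1+\epsilon)$ splits on the closed disc $|\epsilon|\le|s|^{-w}$, over the completed algebraic closure of $k((1/s))$.

Take $w>\max(0,\deg\alpha,\frac12\deg\beta)$. On the disc, $\alpha$ becomes $\alpha+\delta$, where $\delta=\epsilon\alpha+O(\epsilon^2\alpha)$ has norm $<1$. The first equation is solved by $X=X_0+\sum_{e\ge0}F^e\delta$, where $FX_0+X_0=\alpha$. In the second equation we may discard constants and terms of norm $<1$. Its right side becomes
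$$\epsilon B(X_0,\alpha)+\sum_{e\ge0}B(F^e(\epsilon\alpha),\alpha)+\epsilon\beta .$$
The $e$-th summand is Artin--Schreier equivalent to $\epsilon B(\alpha,F^{-e}\alpha)$. Also $X_0=\sum_{e=1}^jF^{-e}\alpha+F^{-j}X_0$, and $\epsilon B(F^{-j}X_0,\alpha)$ has norm $<1$ for large $j$. So the equation is equivalent to $FY+Y=\epsilon\Theta$, with the negligible tail of $\Theta$ omitted. It splits if and only if $\deg\Theta<w$.

If $\deg\beta\le2v$, let $w$ decrease to $v$. If $\deg\beta>2v$, then $\deg\Theta=\deg\beta$, and taking $w$ just below $\deg\beta$ shows that both conditions fail.
\end{proof}

If $\alpha$ and $\beta$ are equivariant, so is $\Theta$. Note also that an Airy sheaf of rank $2^am$ has largest break $m+2^{-a}$ over $k((1/s))$.

\subsection*{2B. Stationary phase}
We identify local Fourier transforms by a standard argument with nearby cycles.

\begin{lem}\label{phase}
Let $\sH$ be a sheaf of generic rank $D$ on the $T$-line. Suppose that the generic fibre of $\FT(\sH)$ is $H^2_c(\A^2,\sN)$, for an Artin--Schreier--Witt sheaf $\sN$ on the plane over $k(x)$. Let $\sL$ be lisse of rank one on the $x$-line, with $\Swan_\infty\sL=D+1$. Suppose that, in suitable affine coordinates $z_1,z_2$ over a finite purely inseparable extension $K$ of $k((1/x))$, the sheaf $\sN\otimes\sL^{-1}$ extends to a lisse sheaf on $\A^2_{\mathcal O_K}$ with special fibre $\Psi[cz_1z_2+g(z_1,z_2)]$, where $c\ne0$ and $g$ is additive. Then $\sH|_I\cong\FT(\sL)|_I$.
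\end{lem}

\begin{proof}
Take coefficients in the extended sheaf. By local acyclicity of smooth morphisms \cite[XIII, 2.1]{SGA7}, there are inertia-equivariant maps
$$H^2_c(\A^2_k)\to H^2_c(\A^2_{\bar K})\to H^2(\A^2_{\bar K})\to H^2(\A^2_k)$$
whose composite forgets supports. The special fibre is a translate of $\Psi[cz_1z_2]$, so the composite is an isomorphism of lines. Hence the local monodromy of $\FT(\sH)$ at $\infty$ contains that of $\sL$. By the local Fourier transform, $\sH|_I$ contains $\FT(\sL)|_I$, and the ranks agree.
\end{proof}

\section{Local systems with infinite monodromy groups}
For $\kappa\ge3$ and $b,a_1,\dots,a_\kappa\in k$ with $a_\kappa\ne0$, consider the Airy sheaf of rank $2^\kappa$
\begin{equation}\label{U}
\sU=\FT(\sM),\qquad\sM=\Psi\Bigl[x,\ bx,\ \sum_{i=1}^\kappa a_ix^{1+2^i}\Bigr].
\end{equation}
With $y=x^2+hx$ we have $[x,0,0]+[x+h,0,0]=[h,y,h^2y]$. The other terms of $\sM$ contribute only sheaves of conductor $\le1$ to $\sM(x+h)\otimes\sM$. Hence
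\begin{equation}\label{Mcond}
\Swan(\sM^2)=2,\qquad\Swan(\sM(x+h)\otimes\sM^{\pm1})=3\quad(h\ne0).
\end{equation}

\begin{prop}\label{wedge}
Suppose that $G^\circ$ is the image of $\SL(U)$ acting on $V=\Lambda^2U$, where $d:=\dim U\ge5$. Then $\sF$ is equivalent to $\Lambda^2\sU$ for some $\sU$ as in \eqref{U}.
\end{prop}

\begin{proof}
Here $G=\ZB(G)G^\circ$ lies in the image of $\GL(U)$. Since $\pi_1(\A^1)$ has cohomological dimension one, we can write $\sF=\Lambda^2\sU$, where $\sU$ is determined up to a quadratic twist. As $D=d(d-1)/2$, we have $m>1$.

(i) Squaring in the preimage of $Z_0$ in $\GL(U)$ is a $C$-invariant quadratic form on $Z_0$. Suppose it is nonzero. By \eqref{Z0} it is then nondegenerate, so $U=U_0\otimes U_1$, where $U_0\otimes U_0$ is the regular representation of $Z_0$ and the action on $U_1$ is trivial. If $\dim U_1>1$, then $V^{Z_0}\ne0$. If $\dim U_1=1$, then $D$ is even and $V|_{Z_0}$ is multiplicity-free. Both contradict \eqref{Z0}.

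So the preimage is elementary abelian. Since $V^{Z_0}=0$, it acts on $U$ through a set $\Sigma$ of $d$ distinct characters. The group $J$ is transitive on the unordered pairs in $\Sigma$. No cyclic group is, so $Q$ acts nontrivially on $\Sigma$. It acts through multiplication by a $C$-stable group of characters of $Z_0$, which by \eqref{Z0} is the whole character group. Hence $d=2^\kappa$ with $\kappa\ge3$, $m=d-1$, and $J$ acts on $\Sigma\cong\F_d$ as the full affine group $\F_d\rtimes\F_d^\times$.

Write $\sU|_I=\Ind\xi$, induced from the stabilizer of $0\in\Sigma$. The $Z_0$-invariants in $\End(U)$ form $\Ind1$. Their complement has dimension $2D$ and slope $1+1/D$. By \eqref{rigid}, $\Swan(\End U)=d^2-1$, so $\Swan(\Ind1)=d-3$. Thus
\begin{equation}\label{ind}
r(\End U)=2,\qquad\Swan(\Ind\nu)=d-3+\Swan(\nu)\quad\text{for every character }\nu .
\end{equation}

(ii) The irreducible representation $\Sym^2U$ of $G$ restricts to $I$ as the sum of $\Ind\xi^2$ and a part of dimension $D$ and slope $1+1/D$. Since $d<D$, the slopes of $\Ind\xi^2$ are $\le1$. Twisting $\sF$ by a suitable $\Psi[hT]$, and $\sU$ by a square root of it, we make one of these slopes $<1$. Then $\Swan(\xi^2)\le2$. But $h^1_c(\Sym^2\sU)=\Swan(\xi^2)-2$. Therefore
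\begin{equation}\label{sym}
\Swan(\xi^2)=2,\qquad h^1_c(\sU\otimes\sU)=1 .
\end{equation}
We can now write $\xi=\xi_0\eta$ with $\Swan(\xi_0)=4$ and $\eta^2=1$.

The extension of $k((1/s))$ cut out by the action on $\Sigma$ has degree $d$ and the single break $d-3$. Over this extension $\xi_0$ has conductor $4(d-1)$. So the ratio of two of its conjugates has conductor at most $4(d-1)-(d-3)=3d-1$. In the upper numbering of $k((1/s))$ this is
$$v:=d-3+(2d+2)/d=d-1+2/d,$$
which is the largest break of $\sF$. Hence the ramification groups beyond $v$ act by scalars on $\Ind\xi_0$ and on $\Ind\xi$, and so also on $\Ind\eta$.

(iii) We show that, after a quadratic twist of $\sU$, all slopes of $\Ind\eta$ are $\le1$. The monomial representation $\Ind\eta$ is given by a cocycle $c$ on $I$ with values in the space of functions $\Sigma\to\F_2$. Let $\sP_i$ be the subspace of functions of degree $\le i$. Let $\alpha'$ be the equivariant odd polynomial describing the action on $\Sigma$ by translations. It has degree $d-3$. So the weights of $\Sigma$ are the $-2^l$, and the exponents in $\alpha'$ have the form $d-1-2^l$ with $1\le l<\kappa$. For $i\ge1$, the weights of $\sP_i/\sP_{i-1}=\Lambda^i\Sigma^\vee$ are the integers in $[1,d-1]$ with $i$ nonzero binary digits, each occurring once.

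Choose $c$ in its cohomology class with values in $\sP_i$, with $i\ge1$ minimal. Modulo $\sP_{i-1}$ it is described by an equivariant odd polynomial $\alpha''$ of degree $j\le d-1$. Among these choices take $j$ minimal. We apply Lemma \ref{theta} to $(\sP_i/\sP_{i-2})\rtimes\Sigma$. Its commutator is the contraction of $\Sigma$ with $\Lambda^i\Sigma^\vee$, and
$$\Theta=\sum_{e\ge0}\langle\alpha',F^{-e}\alpha''\rangle+\sum_{e\ge1}\langle F^{-e}\alpha',\alpha''\rangle+\beta .$$

Suppose $i\ge2$. Then $\alpha''\neq0$, and $\deg\Theta\le v$ by (ii). Let $2^{e+1}$ be the lowest binary digit of $j$ other than $1$. The leading terms of $\alpha'$ and $F^{-e}\alpha''$ have a nonzero contraction, of degree
$$d-3+j/2^e\ge d-1+2^{-e}>v .$$
This term must cancel. Comparing $2$-adic valuations of exponents, we see that $e\ge1$ and
$$d-3+j/2^e=j'+(d-1-2^l)/2^e$$
for some odd $j'\le j$ and some $l\ge1$. Multiplying by $2^e$ and reducing modulo $2^{e+1}$ gives $2^{e+1}\mid2+2^l$, so $e=l=1$. Then $j'=(d-3+j)/2\le j$ and $j\equiv1\pmod4$, so $j=d-3$.

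Let $f$ be the leading coefficient of $\alpha''$, in a basis of its weight space. The cancellation is an equation $c_1f^{1/2}+c_2f=0$ with $c_1\ne0$, which has at most one nonzero root. Now consider the coboundary of the characteristic function of $0\in\Sigma$. It has values in $\sP_{\kappa-1}=\sP_i$, its polynomial has degree $d-3$, and its breaks are $\le v$. So its leading coefficient is the same root. Adding it to $c$ lowers $j$ or $i$, a contradiction.

Thus $i=1$, so $j\le1$ and $\deg(\Theta-\beta)\le d-2$. Here $\beta$ has weight $0$, so it is a polynomial in $T$. Twisting by $\Psi[\beta]$ removes it, and Lemma \ref{theta} proves the claim.

(iv) By \eqref{ind} we now have $\Swan(\eta)\le3$, $\Swan(\xi)=4$, and $\Swan(\sU)=d+1$. As $\sU|_I$ is irreducible, $\sU=\FT(\sM)$ is an Airy sheaf. By \eqref{planch} and \eqref{sym}, $\Swan(\sM^2)=2$. So after scaling $x$ we have $\sM=\Psi[x,bx,g(x)]$, with $g=\sum g_jx^j$ odd of degree $d+1$. By \eqref{planch} and \eqref{ind}, $\Psi[g(x+h)+g(x)]$ has conductor $\le3$ for general $h$. For odd $i$, the coefficient of $x^i$ in its Artin--Schreier reduction is
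$$\sum_{e\ge0}\ \sum_{j>2^ei}\binom{j}{2^ei}g_j^{1/2^e}h^{j/2^e-i},$$
and the exponents of $h$ here are distinct. If an exponent $j$ of $g$ had three or more nonzero binary digits, the highest being $2^l$, then this coefficient would be nonzero for $i=1+2^l\ge5$. So $g$ is as in \eqref{U}, up to a linear term.
\end{proof}

\begin{thm}\label{infinite}
Suppose that $\sF$ is primitive and not quasi-self-dual, and that $G$ is infinite. Then either $G^\circ=\SL_D$, or $\sF$ is equivalent to $\Lambda^2\sU$ with $\sU$ as in \eqref{U}. Conversely, each such $\Lambda^2\sU$ is an Airy sheaf with $G^\circ=\SL_{2^\kappa}/\{\pm1\}$; in particular it is primitive and not quasi-self-dual.
\end{thm}

\begin{proof}
(i) By Proposition \ref{structure}, $V$ is a non-self-dual irreducible representation of the simple group $G^\circ$, with $2D\le\dim G^\circ$. Up to duality, such a representation is the standard representation of $\SL_D$, the exterior square for $\SL_d$ with $d\ge5$, a half-spin representation of $\mathrm{Spin}_{10}$, or the $27$-dimensional representation of $E_6$. In each case $G=\ZB(G)G^\circ$.

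For $\mathrm{Spin}_{10}$, the representation $\Sym^2V$ has an irreducible summand of dimension $10<16$, contrary to Lemma \ref{small}. For $E_6$, \eqref{Z0} gives an elementary abelian subgroup $Z_0\le G^\circ$ of order $2^{18}$. But such a subgroup normalizes a maximal torus \cite{BS}, so its order is at most $2^6\cdot2^7$. Proposition \ref{wedge} now gives the first assertion.

(ii) Let $\sU$ be as in \eqref{U}. By \eqref{Mcond} it is primitive and not quasi-self-dual. Its rank is a power of $2$, so its monodromy is infinite by Theorem \ref{finite} below, whose proof uses only \S1. By (i) its connected monodromy group is $\SL_{2^\kappa}$. Hence $\Lambda^2\sU$ and $\Sym^2\sU$ are irreducible, and each has $r\ge1$.

By \eqref{planch} and \eqref{Mcond}, $h^1_c(\sU^{\otimes2}\otimes\Psi[hT])$ equals $2$ for $h\ne0$ and $1$ for $h=0$. So both summands have $r=1$, and one of them, say $W$, has $h^1_c(W\otimes\Psi[hT])=r(W)$ for every $h$. Then all slopes of $W$ exceed $1$ and $\Swan(W)=\dim W+1$, so $W$ is Airy. By (i), $W$ is not $\Sym^2\sU$.
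\end{proof}

\section{Candidates for finite monodromy groups}

\begin{thm}\label{finite}
Suppose that $\sF$ is primitive and not quasi-self-dual, and that $G$ is finite. Then either $D=q_0(q-1)$ and $\Sz(q)\le G\le\{\pm1\}\times\Sz(q)$ with $q\ge8$, or $D=28$ and $2.\Ru\le G\le\mu_4\circ2.\Ru$.
\end{thm}

\begin{proof}
Let $L$ be as in Proposition \ref{structure}, and put $S:=L/\ZB(L)$. We take character degrees from \cite{ATLAS}, \cite{TZ}, and \cite{Lu}. They show that $|\Out(S)|<D^2$. The irreducible representations of $G/L$ have degree at most $|\Out(S)|^{1/2}$, so $G/L$ is an elementary abelian $2$-group by Lemma \ref{small}. The results of \S1 now give three constraints.
\begin{enumerate}
\item[(F1)] The character $\varphi$ of $V|_L$ is not real, and has values in $\Q(\mu_{2^\infty})$. In particular $\ZB(L)$ is a $2$-group.
\item[(F2)] Every representation of $G$ in characteristic $\ne2$ that is nontrivial on $L$ has dimension $\ge D$.
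\item[(F3)] Suppose $m>1$, and let $o$ be the order of $2$ modulo $m$. Then $S$ contains an elementary abelian subgroup of order $2^o$. It also contains an element of order $m$ normalizing a $2$-subgroup of $G/\ZB(G)$ of order at least $2^{o+2a}$.
\end{enumerate}
For the last assertion, note that $Q$ has an irreducible representation of degree $2^a$ on which $Z_0$ and $\ZB(G)\cap Q$ act by scalars.

(a) Suppose that $S$ is sporadic, or is one of
$${}^2F_4(2)',\ \PSL_3(4),\ \PSU_6(2),\ \Sp_6(2),\ \Omega_8^+(2),\ G_2(4),\ F_4(2),\ {}^2E_6(2),\ \Sz(8).$$
By (F2), $D$ is at most the least degree of a character of $\Aut(S)$ that is nontrivial on $S$. By \cite{ATLAS}, the pairs $(L,D)$ in this range that satisfy (F1) are $(\Sz(8),14)$, $(2.\Ru,28)$, and
$$(M_{11},10),\quad(2.M_{12},10),\quad({}^2F_4(2)',26\text{ or }27),\quad(\Ru,378),\quad(4_2.\PSL_3(4),20).$$
The displayed pairs violate (F3). Indeed, $M_{11}$ and $M_{12}$ have $2$-rank less than $4$. For $D=26,27,378$ we have $o=12,18,18$, and $2^o$ does not divide $|S|$. In the last case a Sylow $2$-subgroup of $\PSL_3(4)$ would be normalized by an element of order $5$.

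(b) Suppose $S=\mathsf A_j$ with $j\ge7$. Then $D\le j-1$ by (F2). The only nonreal characters in this range are those of degree $4$ of $2.\mathsf A_7$, with field $\Q(\sqrt{-7})$. They violate (F1).

(c) Suppose that $S$ is of Lie type over $\F_u$ with $u$ odd, and let $\mathbf G$ be the adjoint algebraic group. The nonreal characters of $\SL_2(u)$ have field $\Q(\sqrt{-u})$, so $S\ne\PSL_2(u)$. Since $G/L$ has exponent $\le2$, a subgroup of index at most $2$ in $G$ acts on $\mathrm{Lie}(\mathbf G)$. The index is $1$ unless $u$ is a square or $S=G_2(3^f)$. So (F2) gives $D\le\dim\mathbf G$, or $D\le2\dim\mathbf G$ in the two exceptional situations.

As $\ZB(L)$ is a $2$-group, the tables of minimal degrees leave only $\PSU_3(3)$, $\mathrm{PSp}_4(3)$, $\mathrm{PSp}_6(3)$, and $G_2(3)$. Their characters in this range are real or involve $\sqrt{-3}$, apart from two characters of degree $7$ of $\PSU_3(3)$. These violate (F3), because $\PSU_3(3)$ has $2$-rank $2$.

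(d) In the remaining cases $S$ is of Lie type over $\F_u$ with $u$ even, and $L=S$. Suppose that $S$ is classical, and let $\hat S$ be the corresponding group $\GL$, $\GU$, $\Sp$, or $\Omega^\pm$. Let $g=g_sg_u$ be the Jordan decomposition of an element of $[\hat S,\hat S]$. The Galois automorphism that inverts roots of unity of $2$-power order and fixes those of odd order acts on the values of $\varphi$ as complex conjugation. So $\overline{\varphi(g)}=\varphi(g_sg_u^{-1})$.

The centralizer of $g_s$ in $\hat S$ is a product of groups of the four types above. In characteristic $2$ their unipotent elements are real: use the Jordan form for $\GL$ and $\GU$, \cite{Gow} for $\Sp$, and \cite{Ram} for $\Omega^\pm$. So $g_sg_u^{-1}$ is conjugate to $g$ in $\hat S$, and the sum of the $\hat S$-conjugates of $\varphi$ is real. These conjugates are odd in number. Hence one of them is real, and so is $\varphi$. This contradicts (F1).

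(e) Suppose that $S$ has type $G_2$, ${}^3D_4$, $F_4$, $E_6$, ${}^2E_6$, $E_7$, or $E_8$. By \cite{Lu}, $S$ has a unique nontrivial character of least degree $d_1$, which is therefore real and invariant. Except in type $E_6$, the group $G/\ZB(G)S$ is cyclic, so this character extends to $G/\ZB(G)$ and $D\le d_1$. In type $E_6$ we have $|G/\ZB(G)S|\le4$, so $D\le2d_1$, which is less than the second smallest nontrivial degree. In all cases $D=d_1$, contrary to (F1).

(f) For $S={}^2F_4(u)$ or $\Sz(u)$ with $u\ge8$, the group $\Out(S)$ has odd order. So $G=\ZB(G)\times S$, and $D$ is the least nontrivial degree of $S$. For ${}^2F_4(u)$ this gives $m=(u^2-1)(u^3+1)$, which exceeds the order of every maximal torus, contrary to (F3).

Thus $(L,D)$ is $(\Sz(q),q_0(q-1))$ or $(2.\Ru,28)$. In both cases $|\Out(S)|$ is odd, so $G=\ZB(G)L$. Finally, $\ZB(G)/\ZB(L)$ is cyclic of exponent $\le2$.
\end{proof}

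\section{Local systems for the Suzuki groups}
A Sylow $2$-subgroup $U$ of $\Sz(q)$ is the group $\Gamma$ of \S2A with $A=N=\F_q$ and $B(x,x')=x^{q_0}x'$. Its normalizer is $U\rtimes\mu_{q-1}$, where $\zeta\cdot(x,z)=(\zeta^tx,\zeta z)$. Here $t(q_0+1)=D+1$ with $D=q_0(q-1)$. Over the central character $(-1)^{\Tr(z)}$ there are two irreducible representations $\rho,\bar\rho$ of $U$, of degree $q_0$. Inducing them to the normalizer gives the restrictions of the two representations of $\Sz(q)$ of degree $D$.

On $\F_q\otimes R$ we use the coordinates $x\otimes r\mapsto(x^{2^i}r)_i$, indexed by $i\in\Z/(2n+1)\Z$. Then $(F\alpha)_i=\alpha_{i-1}^2$, and $\Tr$ is the sum of the coordinates. An element $r\in R$, when used as an element of $\F_q\otimes R$, means $(r,0,\dots,0)$. Let $\sV(r)$ be the sheaf attached to $\sT(r,0)$ and $\rho$. Put
$$\sQ(w):=\Psi\Bigl[w,\sum_{i=1}^nw^{1+2^i}\Bigr],\qquad\text{so that }\ \sL_q=\sQ(x^t),\quad\sQ^{-1}\cong\sQ\otimes\Psi[w].$$
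As in \cite[\S9B]{AKNOT}, we use the fact that $\sQ$ behaves like a quadratic form:
\begin{equation}\label{quad}
\sQ(w+h)\cong\sQ(w)\otimes\sQ(h)\otimes\Psi\Bigl[wh+\sum_{i=1}^n(w^{2^i}h+wh^{2^i})\Bigr].
\end{equation}

\begin{lem}\label{heis}
After interchanging $\rho$ and $\bar\rho$ if necessary, $\sV\cong\FT(\sQ)$.
\end{lem}

\begin{proof}
Apply Lemma \ref{theta} to the quotient of $U$ by the kernel of $\Tr:N\to\F_2$. It shows that all slopes of $\sV$ are $1+1/q_0$. So $\sV=\FT(\sN)$ with $\sN$ of rank one.

For $\xi\in k$ put $c:=\xi^q+\xi$ and $h:=(\xi+\xi^2)^{q_0}$. Then $c=\sum_{i=-n}^nh^{2^i}$. Formula \eqref{gauge} with $\Xi=(\xi,\xi^2,\dots,\xi^{q/2})$ gives $\sV(r+c)\cong\sV(r)\otimes\Psi[hr]$. Equivalently, $\sN(w+h)\cong\sN\otimes\Psi[cw]$. By \eqref{quad}, $\sQ$ satisfies the same relation. So $\sN\otimes\sQ^{-1}$ is invariant under all translations.

If its conductor were $\ge2$, its Fourier transform would be a nonzero lisse sheaf isomorphic to all of its twists by the $\Psi[hT]$, which is impossible. Hence $\sN\cong\sQ\otimes\Psi[ew]$ for some $e\in k$. The torsor is defined over $\F_2$, and Frobenius acts on $U$ by a field automorphism. This automorphism has odd order and fixes the central character, so it fixes $\rho$. Thus $e\in\F_2$, and $\sN\cong\sQ^{\pm1}$.
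\end{proof}

\begin{prop}\label{suz-unique}
Let $\sF=\FT(\sL)$ have rank $q_0(q-1)$ and group $G=\Sz(q)$. After scaling $T$, the local $G$-torsor at $\infty$ is induced from $\sT(s^t,bs)$ for some $b\in k$, where $s^{q-1}=T$. With this scaling, $\sL\cong\sL_q^{\pm1}\otimes\Psi[cx]$ for some $c\in k$.
\end{prop}

\begin{proof}
(i) The group $J$ normalizes a nontrivial $2$-subgroup, and $m=q-1$ divides $|J|$. So we may assume that $J\le U\rtimes\mu_{q-1}$, with $J$ mapping onto $\mu_{q-1}$. Write the local torsor as $\sT(\alpha,\beta)$ with $\alpha,\beta$ odd. Its largest break is $q-1+2^{-n}$. Hence $\deg\alpha\le q-1$, and $\deg\Theta=q-1+2^{-n}$ by Lemma \ref{theta}. In particular tame inertia acts on $N\otimes k$ with $2^{-n}$ as one of its weights. After applying a field automorphism, we may therefore assume that $I\to\mu_{q-1}$ is the Kummer character.

The exponents in the coordinate $\alpha_i$ are odd, at most $q-1$, and congruent to $2^it$ modulo $q-1$. Therefore $\alpha_i=0$ for $n<i\le2n$, and
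$$\alpha_i=c_is^{t_i},\qquad t_i:=q-1-2^{i+1}(q_0-1)\qquad(0\le i\le n).$$
The terms of $\Theta-\beta$ are $\alpha_n\alpha_0$ and the $\alpha_i\alpha_j^{1/2^e}$ with $e\ge1$ and $e\equiv j-i\pm n\pmod{2n+1}$. For the latter we have $e\ge n+j-i$. On the other hand $t_j<2^{2n+1}$, so $t_i+t_j/2^e>q-1$ requires $e\le n-i$. Hence the terms of $\Theta-\beta$ of degree $>q-1$ are exactly
\begin{equation}\label{suzterms}
c_i\,c_0^{2^{i-n}}s^{q-1+2^{i-n}}\qquad(0\le i\le n).
\end{equation}
None of these exponents is an odd integer. So $c_0\ne0$, $c_1=\dots=c_n=0$, and $\deg\beta\le q-1$. Equivariance gives $\beta=bs$, and scaling $s$ makes $c_0=1$.

(ii) After passing to the dual if necessary, $\sF|_I$ is the local monodromy of the direct image $\sH$ of $\sV(s^t)\otimes\Psi[bs]$ under $s\mapsto s^{q-1}$. By Lemma \ref{heis}, $\FT(\sH)$ is the $H^2_c$ of
$$\sN=\sQ(w)\otimes\Psi[ws^t+xs^{q-1}+bs].$$
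Put $y:=x^t$, $s=x^{q_0}\sigma$, and $w=y+\omega$. By \eqref{quad}, $\sN=\sQ(y)\otimes\sQ(\omega)\otimes\Psi[\Phi]$, where
$$\Phi=\omega\Bigl(y^{q_0}\sigma^t+\sum_{i=0}^ny^{2^i}\Bigr)+y\sum_{i=1}^n\omega^{2^i}+y^{q_0+1}(\sigma^t+\sigma^{q-1})+bx^{q_0}\sigma .$$
The first bracket has a root $\sigma_0=1+y^{-q_0/2}+O(y^{-3q_0/4})$ in $k((1/x))$. Substitute
$$\omega=y^{-1/2}z_1,\qquad\sigma=\sigma_0+y^{1/2-q_0}z_2 .$$
We compute modulo constants in $k$ and polynomials in $z_1,z_2$ whose coefficients have negative degree in $x$. The first two terms of $\Phi$ give $z_1z_2+z_1^2$, and the last gives $bx^{q_0}$. We have $\sigma^t+\sigma^{q-1}=(\sigma+1)^2g(\sigma)$ for a polynomial $g$ with $g(1)=1$. So the third term gives $y+y^{2-q_0}z_2^2$. The sheaf $\sQ(\omega)$ has trivial reduction. Lemma \ref{phase} therefore applies, with the rank one sheaf
$$\sQ(y)\otimes\Psi[y+bx^{q_0}]\cong\sL_q^{-1}\otimes\Psi[b^{1/q_0}x].$$
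Since an Airy sheaf is determined by its restriction to $I$, this sheaf is $\sL$.
\end{proof}

\begin{thm}\label{suzuki}
The sheaf $\sF_q$ has group $\Sz(q)$. Every Airy sheaf of rank $q_0(q-1)$ with group $\Sz(q)$ or $\{\pm1\}\times\Sz(q)$ is equivalent to $\sF_q$.
\end{thm}

\begin{proof}
The Suzuki curve $y^q+y=x^{q_0}(x^q+x)$ is a Galois covering of $\mathbb P^1$ with group $\Sz(q)$. It is branched only over $0$ and $\infty$, with inertia groups cyclic of order $t$ and $U\rtimes\mu_{q-1}$ respectively \cite{Gr}. Over its quotient by $U$ it is the torsor $\sT(r,0)$. So its largest break at $\infty$ is $(1+1/q_0)/(q-1)$, and its last ramification group is $\ZB(U)$.

Pull back by the $t$-th power map. By Abhyankar's lemma the result is \'etale over $\A^1$, and it is connected because $\Sz(q)$ is perfect. In a representation of degree $D$ all its slopes are $t(q_0+1)/D=1+1/D$. So we obtain an Airy sheaf with group $\Sz(q)$. By Proposition \ref{suz-unique}, it differs from $\sF_q$ at most by duality and an affine change of $T$. This proves the first assertion.

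If $G=\{\pm1\}\times\Sz(q)$, then the projection to $\{\pm1\}$ is some $\Psi[hT]$. Twisting by it reduces the second assertion to Proposition \ref{suz-unique}.
\end{proof}

\section{Local systems for the Rudvalis group}

\subsection*{6A. A $2$-local subgroup}
Put $\hat R:=\mu_4\circ2.\Ru\le\GL(V)$, where $\dim V=28$. We use the following facts from \cite{ATLAS} and \cite{Wi}. A Sylow $7$-subgroup $C$ of $\Ru$ has order $7$ and centralizer $C\times E$, where $E\cong2^2$. Each involution of $E$ has centralizer $E\times\Sz(8)$, and lifts to elements of order $4$ in $2.\Ru$. The maximal subgroups of $\Ru$ of order divisible by $2^7\cdot7$ are
\begin{equation}\label{max}
2^6\cdot G_2(2),\qquad(E\times\Sz(8)):3,\qquad2^{3+8}:\SL_3(2).
\end{equation}
The faithful characters of $2.\Sz(8)$ have degree $\ge40$. So $E\times\Sz(8)$ lifts to $Q_8\times\Sz(8)$, and $V$ is the tensor product of irreducibles of degrees $2$ and $14$.

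Let $P=2^{3+8}$ be chosen so that $C$ lies in a complement $\SL_3(2)$. Let $\hat P$ be the preimage of $P$ in $\hat R$. In this section $\Tr$ is the trace from $\F_8$ to $\F_2$.

\begin{lem}\label{P}
The group $P$ contains $E\times U$, where $U$ is a Sylow $2$-subgroup of $\Sz(8)$. We can identify $E$ with $\{e\in\F_8:\Tr e=0\}$ and $C$ with $\mu_7$ so that the following hold. The group $\hat P$ is a central extension of
$$A=\F_2\oplus E\oplus\F_8\oplus\F_8=\{(\varepsilon,e,x,y)\}\quad\text{by}\quad N=\F_2\oplus\F_8=\{(z_0,z)\},$$
and $\zeta\in C$ multiplies $x,y,z$ by $\zeta^5,\zeta,\zeta$. The coordinates $\varepsilon,z_0$ belong to $\mu_4$, and $x,z$ are the coordinates of \S5 on $U$. The squaring map is
$$\bigl(\varepsilon+\nu(e)+\Tr(xy^2),\ \ x^3+x^4y^2+y+ey\bigr),$$
where $\nu$ is the anisotropic quadratic form on $E$. Finally, $V|_{\hat P\rtimes C}$ is induced from a $4$-dimensional irreducible representation $V_1$ of $\hat P$, on which $N$ acts by $(-1)^{z_0+\Tr z}$.
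\end{lem}

\begin{proof}
(i) Let $P_0$ be the normal subgroup $2^3$ of $P$, and put $\bar P:=P/P_0\cong2^8$. The nontrivial irreducible $\F_2C$-modules have dimension $3$, and $\CB_P(C)\le E$. It follows that $\CB_P(C)=E$, that $E$ embeds in $\bar P$, and that $P_0$ is an irreducible $C$-module. In particular $P_0$ is central in $P$.

For $1\ne e\in E$, commutation with $e$ is a homomorphism $P\to P_0$. Its kernel has order $\ge2^8$ and lies in $E\times\Sz(8)$. So the kernel is a Sylow subgroup $E\times U$, the homomorphism is onto, and $P_0=\ZB(U)$. Thus $\bar P=E\oplus A_x\oplus A_y$ as a $C$-module, with $A_x=U/P_0$ and $A_y\cong P_0$.

Let $\tau\in\SL_3(2)$ be an element of order $3$ normalizing $C$. It acts nontrivially on $E$, since $3\nmid|\Sz(8)|$. The irreducible $\F_2\SL_3(2)$-modules have dimensions $1,3,3,8$, so $\bar P$ must be the one of dimension $8$. This is the module of trace zero $\F_2$-endomorphisms of $\F_8$. Its two nontrivial $C$-summands contain the Frobenius map and its inverse respectively, and these are conjugate in $\SL_3(2)$.

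Squaring is nonzero on $A_x$, and hence also on $A_y$. By equivariance it is an isomorphism $A_y\to P_0$, which we take as the coordinate $y$. Replacing $\tau$ by another element of order $3$ in $C\langle\tau\rangle$, we may assume that it squares $x$. Then it also squares $z$ and $y$. Commutation with $A_y$ identifies $E$ with a $\tau$-stable plane in $\F_8$, which must be the kernel of $\Tr$.

(ii) The preimage of $P_0$ in $2.\Ru$ is $\{\pm1\}\times P_0$. It is central in $\hat P$, because there is no nonzero $\SL_3(2)$-invariant pairing between $P_0$ and $\bar P$. Equivariance under $C$ and $\tau$ now forces the squaring map to be
$$\bigl(\varepsilon+\nu(e)+\gamma\Tr(xy^2),\ \ x^3+\gamma'x^4y^2+y+ey\bigr),\qquad\gamma,\gamma'\in\F_2 .$$
Restricting to $Q_8\times\Sz(8)$ shows that each nontrivial character of $P_0$ has a $4$-dimensional eigenspace in $V$, irreducible under $Q_8\times U$. This gives $V_1$.

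The commutator form of $\hat P$ on $V_1$ therefore has rank $4$. It already has rank $4$ on $E\oplus A_x$, with radical spanned by $x=1$. So this vector is orthogonal to $A_y$, which means that $\gamma=\gamma'$. If $\gamma=\gamma'=0$, the form is the orthogonal sum of a form of rank $2$ on $A_x$ and one of rank $4$ on $E\oplus A_y$. This is impossible, so $\gamma=\gamma'=1$.
\end{proof}

\subsection*{6B. The local monodromy}
The nonzero elements of $E$ are the roots $\theta$ of $\theta^3+\theta+1$. Let $\Gamma_\theta<\hat P$ be the subgroup defined by $e=\varepsilon\theta$. Since $|C|$ is odd, the group $\Gamma_\theta\rtimes C$ is determined by the equivariant squaring map. So we may describe it by the bilinear map
$$B\bigl((\varepsilon,x,y),(\varepsilon',x',y')\bigr)=\bigl(\Tr(y^2x'),\ \ x^2x'+x^4y'^2+y^4y'^4+\theta y\varepsilon'\bigr).$$
Put $s^7=T$ and $S:=\theta s$. For $\lambda\ne0$ and any $b$, define a $\Gamma_\theta\rtimes C$-torsor on $\G_m$ by
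$$\sT_{\theta,\lambda,b}:=\sT(\alpha,\beta),\qquad\alpha=\bigl(\lambda^3S^7,\ \lambda^2S^5+\lambda^{1/2}S^{3/2},\ s\bigr),\qquad\beta=(0,bs).$$

\begin{prop}\label{ru-local}
Over any algebraically closed field of characteristic $2$, the rank $28$ sheaf $\sH$ attached to $\sT_{\theta,\lambda,b}$ and $V$ has the same local monodromy at $\infty$ as some Airy sheaf equivalent to $\sR_{\theta,\lambda}$.
\end{prop}

\begin{proof}
(i) The composite of $B$ with $(z_0,z)\mapsto z_0+\Tr z$ is
$$\Tr\bigl((x+y)^2(x'+y')\bigr)+\Bigl(\Tr\bigl((y^2+y)y'\bigr)+\Tr(\theta y)\varepsilon'\Bigr).$$
Accordingly, the sheaf on the $s$-line attached to $V_1$ is
$$\sV\bigl(\lambda^2S^5+\lambda^{1/2}S^{3/2}+s\bigr)\otimes\sV'\otimes\Psi[bs].$$
Here we may assume, after dualizing, that $\sV=\FT(\Psi[w,w^3])$. The rank two sheaf $\sV'$ belongs to the bilinear form in the large parentheses.

The sheaf $\sV'$ is induced from the abelian subgroup $\Tr(\theta y)=0$. Let $Y^8+Y=s$, and put $u:=\theta Y+\theta^2Y^2+\theta^4Y^4$, so that $u^2+u=S$. Up to a twist by $\Psi[\lambda^3T]$, which does not affect the assertion, $\sV'$ is the direct image from the $u$-line of $\phi\otimes\Psi[\lambda^3uS^7]$. Here $\phi$ is a rank one sheaf whose pullback to the $Y$-line is $\Psi[(Y^2+Y)s]$. This property determines $\phi$ up to a factor $\Psi[cu]$.

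Put $v:=\theta^3(Y^2+Y)$. Then
$$\theta^2u=v+v^2,\qquad(Y^2+Y)s=\theta v^2+\theta^5v^3+\theta^6v^5 .$$
Up to a linear term,
$$\Psi[\theta^2u,\theta^5u^3]=\Psi[v+v^2,\ \theta^6(v+v^2)^3]\cong\Psi[(1+\theta^3+\theta^6)v^3+\theta^6v^5],$$
and $1+\theta^3+\theta^6=\theta^5$. Every $\Psi[c'v]$ is the pullback of some $\Psi[cu]$. Hence $\phi\otimes\Psi[bs]\cong\Psi[\theta^2u,\theta^5u^3+cu]$ for some $c$.

Write the Fourier variable as $\lambda^3\xi$. Then $\FT(\sH)$ is the $H^2_c$, on the $(u,w)$-plane, of
$$\sN=\Psi\bigl[w,\ w^3+\lambda S^3w^2+(\lambda^2S^5+\theta^{-1}S)w+\lambda^3(\xi+u)S^7\bigr]\otimes\Psi[\theta^2u,\ \theta^5u^3+cu].$$

(ii) Put $\eta:=\xi^2+\xi$, $u=\xi^2+\delta$, and $w=\lambda\eta^5+\omega$. Then $S=\eta^2+\delta+\delta^2$. The first factor of $\sN$ is
$$\Psi[\lambda\eta^5,\Phi_0]\otimes\Psi[\omega,\ \Phi_1\omega+\Phi_2\omega^2+\omega^3],$$
where
\begin{align*}
\Phi_0&=\lambda^3\bigl(\eta^{15}+\eta^{10}S^3+\eta^5S^5+(\eta+\delta)S^7\bigr)+\theta^{-1}\lambda\eta^5S,\\
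\Phi_1&=\lambda\eta^5+\lambda^2(\eta^{10}+S^5)+\theta^{-1}S,\\
\Phi_2&=\lambda(\eta^5+S^3).
\end{align*}
Substitute $\omega=\eta^{-1}z_1$ and
$$\delta=\lambda^{-1}\eta^{-3}+\lambda^{-3/2}(\eta^{-5}+\eta^{-11/2})+(1+\theta^{-1})\lambda^{-2}\eta^{-6}+\eta^{-7}z_2 .$$
Write $\equiv$ for congruence modulo constants and modulo polynomials in $z_1,z_2$ whose coefficients have negative degree in $\xi$. Then
$$\Phi_1\omega\equiv\lambda^{1/2}(\eta^3+\eta^{5/2})\omega+\lambda^2z_1z_2,\qquad\Phi_2\omega^2\equiv\lambda(\eta^6+\eta^5)\omega^2 .$$
The sum of the two right sides is Artin--Schreier equivalent to $\lambda^2z_1z_2$. Expanding $\Phi_0$ and using $\delta=O(\eta^{-3})$, we find
$$\Phi_0\equiv\lambda^3\bigl(\eta^{15}+\eta^{16}+(\eta^{14}+\eta^{11})\delta^2+\eta^{12}\delta^3\bigr)+\theta^{-1}\lambda\eta^7+\theta^{-1}\eta^2 .$$
Moreover
\begin{align*}
\lambda^3\eta^{14}\delta^2&=\lambda\eta^8+\eta^4+\eta^3+(1+\theta^{-2})\lambda^{-1}\eta^2+\lambda^3z_2^2,\\
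\lambda^3\eta^{11}\delta^2&\equiv\lambda\eta^5+\eta,\\
\lambda^3\eta^{12}\delta^3&\equiv\eta^3+\lambda^{-1/2}(\eta+\eta^{1/2}).
\end{align*}
The two terms $\eta^3$ cancel, and the terms in the $\eta^{2^j}$ together contribute a factor $\Psi[c'\xi]$. The second factor of $\sN$ differs from its value at $u=\xi^2$ by a sheaf with trivial reduction.

So Lemma \ref{phase} applies, with special fibre $\Psi[\lambda^2z_1z_2+\lambda^3z_2^2]$ and with the rank one sheaf
$$\Psi[\lambda\eta^5,\ \lambda^3\eta^{15}+\theta^{-1}\lambda\eta^7+\lambda\eta^5]\otimes\Psi[\theta\xi,\ \theta^{-1}\xi^3+c''\xi].$$
This sheaf has conductor $29$. Up to a linear term, it is the inverse of the sheaf defining $\sR_{\theta,\lambda}$.
\end{proof}

\begin{prop}\label{ru-unique}
Let $\sF$ be an Airy sheaf of rank $28$ with $2.\Ru\le G\le\hat R$. Then $G=\hat R$, and $\sF$ is equivalent to some $\sR_{\theta,\lambda}$.
\end{prop}

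\begin{proof}
By \eqref{Z0}, the image of $Q$ in $\Ru$ has order at least $8\cdot4^2=2^7$. The tame part of $J$ is cyclic of odd order divisible by $7$, so it has order $7$. In $G_2(2)$ and in $\SL_3(2)$, no element of order $7$ normalizes a nontrivial $2$-subgroup. So by \eqref{max} and Lemma \ref{P}, we may assume that $J\le\hat P\rtimes C$.

Write the local torsor as $\sT(\alpha,\beta)$ with $\alpha,\beta$ odd. Its largest break over $k((1/s))$ is $29/4$. Hence $\deg\alpha\le7$ and $\deg\Theta=29/4$. Thus $1/4$ is a weight of tame inertia on $N\otimes k$. After conjugating by a power of $\tau$, we may assume that $I\to C$ is the Kummer character. The four components of $\alpha$ are then
$$a's^7,\qquad as^7,\qquad(c_0s^5,c_1s^3,0),\qquad(cs,0,0),$$
with $a\in E\otimes k$ and $a',c_0,c_1,c\in k$.

In the $z_0$-component of $\Theta$, the coefficient of $s^{21/2}$ is $\langle a,F^{-1}a\rangle$, and the coefficient of $s^{14}$ is $a'^2+\nu(a)$. Both must vanish. So the line through $a$ is stable under $F$. Hence $a=\theta\otimes\mu$ and $a'=\mu$, for some $0\ne\theta\in E$ and some $\mu\in k$.

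In the $z$-component, use \eqref{suzterms} for the part involving only $x$. The coefficients of $s^8$, $s^{15/2}$, and $s^{29/4}$ are
$$\mu\theta c+c_0c_1,\qquad\mu(\theta c)^{1/2}+c_0^{3/2},\qquad\mu(\theta c)^{1/4}.$$
The first two vanish and the third does not. In particular $a'\ne0$, so $G=\hat R$. Scale $s$ so that $c=1$, and define $\lambda$ by $c_0s^5=\lambda^2S^5$. The two equations give $\mu s^7=\lambda^3S^7$ and $c_1s^3=\lambda S^3$.

In $\F_8\otimes k((s^{-1/2}))$, the elements $(0,\lambda S^3,0)$ and $(\lambda^{1/2}S^{3/2},0,0)$ are Artin--Schreier equivalent. So our torsor agrees with $\sT_{\theta,\lambda,0}$ modulo $N$. The two therefore differ by an equivariant odd polynomial $\beta'$ with values in $N$. By Proposition \ref{ru-local}, both have breaks $\le29/4$. So $\deg\beta'\le7$, and $\beta'=(b'T,bs)$. Thus $\sF\otimes\Psi[b'T]$ has the local monodromy of $\sT_{\theta,\lambda,b}$, and Proposition \ref{ru-local} completes the proof.
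\end{proof}

\subsection*{6C. Existence}

\begin{thm}\label{rudvalis}
For every root $\theta$ of $\theta^3+\theta+1$ and every $\lambda\in k^\times$, the sheaf $\sR_{\theta,\lambda}$ is primitive and not quasi-self-dual, and its geometric monodromy group is $\mu_4\circ2.\Ru$.
\end{thm}

\begin{proof}
(i) We first prove finiteness for a transcendental $\lambda$. Let $\Omega$ be the completed algebraic closure of $k((1/\varrho))$, so that $|\varrho|>1$. Put $\lambda:=\varrho^5$, $s_1:=\varrho^2S$, and $T_1:=s_1^7$.

By Theorem \ref{suzuki} and Proposition \ref{suz-unique}, there is an $\Sz(8)$-torsor on the $T_1$-line over $k$ whose restriction to $k((1/T_1))$ is induced from $\sT(s_1^5,b_1s_1)$, for some $b_1\in k$. Choose $b\in\Omega$ with $bs=b_1s_1$. In the new coordinate, $\sT_{\theta,\lambda,b}=\sT(\alpha^0+\alpha^1,\beta)$ with
$$\alpha^0=(\varrho T_1,\ s_1^5,\ 0),\qquad\alpha^1=\bigl(0,\ \varrho^{-1/2}s_1^{3/2},\ \theta^{-1}\varrho^{-2}s_1\bigr),\qquad\beta=(0,b_1s_1).$$

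Fix $r\in|\Omega^\times|$ with $1<r<|\varrho|^{1/16}$. On the circle $|s_1|=r$, the series $\Xi:=\sum_{e\ge0}F^e\alpha^1$ converges, is equivariant, and satisfies $F\Xi+\Xi=\alpha^1$. In $B$, the large component $\varrho T_1$ of $\alpha^0$ is paired only with the $y$-component of $\Xi$, whose norm is $|\varrho|^{-2}r$. So the correction to $\beta$ in \eqref{gauge} has norm at most $|\varrho|^{-1/2}r^8<1$, and it is equivariantly Artin--Schreier trivial. Hence, over the circle $|T_1|=r^7$,
\begin{equation}\label{circle}
\sT_{\theta,\lambda,b}\cong\sT(\alpha^0,\beta).
\end{equation}

Let $\iota\in\Gamma_\theta$ be the element with $\varepsilon=1$ and all other coordinates zero. It is an involution in $\mu_4\circ Q_8$, so it centralizes $\Sz(8)$. On the disc $|T_1|\le r^7$, form the product of the $\langle\iota\rangle$-torsor $X^2+X=\varrho T_1$ with the $\Sz(8)$-torsor above, and induce it to $\hat R$. Since $r>1$, every element of $k((1/T_1))$ converges on the circle. So the restriction of this $\hat R$-torsor to the circle is induced from $\sT(\alpha^0,\beta)$.

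On the disc $|T_1|\ge r^7$ about $\infty$, induce $\sT_{\theta,\lambda,b}$ to $\hat R$ and normalize over $\infty$. By \eqref{circle}, the two coverings glue to a finite covering of the rigid analytic projective line with an action of $\hat R$. By rigid GAGA it is algebraic; cf.\ \cite{Ray}. We obtain an \'etale $\hat R$-torsor on $\A^1_\Omega$ whose local monodromy at $\infty$ is that of $\sT_{\theta,\lambda,b}$.

By Proposition \ref{ru-local}, the associated lisse sheaf of rank $28$ is an Airy sheaf equivalent to $\sR_{\theta,\lambda}$. So $\sR_{\theta,\lambda}$ has finite monodromy for this transcendental $\lambda$.

(ii) The rank one sheaves defining the $\sR_{\theta,\lambda}$ all have conductor $29$. By Deligne's semicontinuity theorem, the $\sR_{\theta,\lambda}$ are the fibres of a lisse sheaf on $\G_m\times\A^1$ over $k$. The monodromy group of this sheaf normalizes that of the geometric generic fibre, which is finite and irreducible by (i). It is therefore finite modulo scalars. The monodromy group of each fibre has finite centre, so it is finite.

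(iii) Write $\sR_{\theta,\lambda}=\FT(\sL)$. For $h\notin\F_2$, the term $\lambda^3(h^2+h)^2y^{13}$ shows that $\sL(x+h)\otimes\sL^{\pm1}$ has conductor $25$. Also $\sL(x+1)\cong\sL\otimes\Psi[\theta x]$, and $\sL^2$ has conductor $9$. So $\sR_{\theta,\lambda}$ is primitive and not quasi-self-dual. Since $28$ is not of the form $q_0(q-1)$, Theorem \ref{finite} and Proposition \ref{ru-unique} show that its group is $\hat R$.
\end{proof}

\section{The classification of monodromy groups}
We can now state the main result.

\begin{thm}\label{main}
Let $\sF$ be a primitive Airy sheaf of rank $D\ge2$ on $\A^1/\overline{\F_2}$ which is not quasi-self-dual, and let $G$ be its geometric monodromy group. Then exactly one of the following holds.
\begin{enumerate}[\rm(a)]
\item $\sF$ is equivalent to $\sF_q$ for some $q=2^{2n+1}\ge8$, and $G$ is $\Sz(q)$ or $\{\pm1\}\times\Sz(q)$.
\item $\sF$ is equivalent to some $\sR_{\theta,\lambda}$, $D=28$, and $G=\mu_4\circ2.\Ru$.
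\item $\sF$ is equivalent to $\Lambda^2\sU$ with $\sU$ as in \eqref{U}, $D=2^{\kappa-1}(2^\kappa-1)$, and $G^\circ=\SL_{2^\kappa}/\{\pm1\}$.
\item $G$ contains $\SL_D$ with index at most $2$.
\end{enumerate}
Conversely, all the sheaves named in {\rm(a)}, {\rm(b)}, and {\rm(c)} are primitive Airy sheaves, are not quasi-self-dual, and have the stated groups.
\end{thm}

\begin{proof}
If $G$ is infinite, apply Theorem \ref{infinite}, recalling that $\det V$ has order at most $2$. If $G$ is finite, apply Theorem \ref{finite}, Theorem \ref{suzuki}, and Proposition \ref{ru-unique}. The converse follows from Theorems \ref{infinite}, \ref{suzuki}, and \ref{rudvalis}, together with the fact that $\sF_q$ is primitive \cite[Theorem 5.5]{AKNOT}. It is not quasi-self-dual because its group is perfect and its character is not real.
\end{proof}

For the sheaves of \cite{AKNOT} we obtain the following criterion. We do not assume that $f$ is a polynomial in $x^t$.

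\begin{cor}\label{cor-source}
Let $q=2^{2n+1}\ge8$, let $f\in k[x]$ have degree $(q_0+1)t$, and let $G$ be the geometric monodromy group of $\sF(q,f)$.
\begin{enumerate}[\rm(i)]
\item If $f=f_q+\epsilon x^t+cx+g^2+g$ with $\epsilon\in\F_2$, $c\in k$, and $g\in k[x]$, then $G=\Sz(q)$.
\item If $q=8$ and $\Psi[x^5,f]\cong\sL_8(x+b)^{\pm1}\otimes\Psi[cx]$ with $b\in\F_{16}^\times$ and $c\in k$, then $G=\{\pm1\}\times\Sz(8)$.
\item In every other case, $G$ contains $\SL_D$ with index at most $2$.
\end{enumerate}
\end{cor}

\begin{proof}
In (i), $\sF(q,f)$ is a translate of $\sF_q$ or of its dual. In (ii), it is the twist of such a translate by $\Psi[bT]$. So both follow from Theorem \ref{suzuki}.

The proofs of \cite[Theorems 5.5--5.7]{AKNOT} show that every $\sF(q,f)$ is primitive and not quasi-self-dual. The rank $2^n(2^{2n+1}-1)$ excludes cases (b) and (c) of Theorem \ref{main}. In case (a), $\Psi[x^t,f]\cong\sL_q(ax+b)^{\pm1}\otimes\Psi[cx]$. Squaring gives $\Psi[x^t]\cong\Psi[(ax+b)^t]$. Thus $a^t=1$, and we may take $a=1$. If $q\ge32$, the exponent $t-2q_0$ is odd and greater than $t/2$. Its coefficient in $(x+b)^t$ is $b^{2q_0}$, so $b=0$. If $q=8$, the condition is $b^{16}=b$. So we are in (i) or (ii).
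\end{proof}

In particular the finiteness hypothesis of \cite[Theorem 9.14]{AKNOT} always holds, and that theorem gives the arithmetic monodromy groups of all the $\sF_q$. Finally, primitivity is not needed to describe the sheaves with finite monodromy.

\begin{cor}
Let $\FT(\sL)$ be an Airy sheaf on $\A^1/\overline{\F_2}$ which is not quasi-self-dual. It has finite monodromy if and only if $\sL$ is the pullback, by a nonzero additive polynomial, of a sheaf $\sL'$ whose Fourier transform is equivalent to some $\sF_q$ or some $\sR_{\theta,\lambda}$.
\end{cor}

\begin{proof}
If $\sL$ is the pullback of $\sL'$ by an additive isogeny, then $\FT(\sL)$ is the direct image of $\FT(\sL')$ by the transposed isogeny. So one has finite monodromy if and only if the other does.

If $\sL(x+h)\cong\sL$ with $h\ne0$, then $\sL$ descends along $x\mapsto x^2+hx$, and this halves the rank of the Fourier transform. Repeating, we reach an $\sL'$ that is fixed by no nonzero translation. A relation $\sL'^{-1}\cong\sL'(x+h)$ would pull back to such a relation for $\sL$, so there is none. This excludes $\Swan(\sL')=2$, since $\Psi[cx,c'x]$ satisfies the relation with $h=1/c$. Hence Theorem \ref{main} applies to $\FT(\sL')$.
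\end{proof}

\end{document}
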